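\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}

\title{The counting problem for binary cubic forms: beyond Landau's exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N^\pm(X)$ be the number of cubic rings $R$ with $0<\pm\operatorname{Disc}(R)\le X$, each counted with weight $1/|\operatorname{Aut}(R)|$. We show that Shintani's two-term asymptotic formula for $N^\pm(X)$ holds with error term
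\[O\big(X^{13/23+\epsilon}\big),\]
where Landau's method gives the exponent $3/5$. We deduce the same error term for classes of irreducible binary cubic forms, and an asymptotic formula for the number of cubic fields with discriminant in any interval of length $X^{13/23+\epsilon}$ near $\pm X$.
\end{abstract}
\maketitle

\section{Introduction}

The study of the average class number of binary cubic forms begins with Davenport. In \cite{Dav} he proves that the number $N^\pm_{\mathrm{irr}}(X)$ of $\GL_2(\Z)$-classes of irreducible integral binary cubic forms of discriminant $D$ with $0<\pm D\le X$ satisfies
\[N^\pm_{\mathrm{irr}}(X)=\frac{\pi^2C^\pm}{72}X+O(X^{15/16}),\qquad C^+=1,\quad C^-=3.\]
Shintani \cite{Sh1,Sh2} continued the associated Dirichlet series to the whole plane, found a second pole, and obtained
\begin{equation}\label{eq:irr}
N^\pm_{\mathrm{irr}}(X)=\frac{\pi^2C^\pm}{72}X+\gamma^\pm X^{5/6}+O(X^{\theta+\epsilon})
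\end{equation}
with $\theta=\frac23$. Here $\gamma^-=\sqrt3\,\gamma^+=(2\pi)^{1/3}\zeta(\frac23)\Gamma(\frac13)/(10\,\Gamma(\frac23))$.

Shintani's zeta functions count reducible forms too. By the Delone--Faddeev correspondence their partial sums are, up to a factor $2$, the counting functions
\[N^\pm(X)=\sum_{0<\pm\operatorname{Disc}(R)\le X}\frac1{|\operatorname{Aut}(R)|}\]
of isomorphism classes of cubic rings. Landau's method shows that
\begin{equation}\label{eq:rings}
N^\pm(X)=\frac{\pi^2(C^\pm+3)}{72}X+\gamma^\pm X^{5/6}+O(X^{\theta+\epsilon})
\end{equation}
with $\theta=\frac35$. See Sato and Shintani \cite{SS}, and \cite{LDTT,BTT} for uniform versions. The exponent $\frac35$ comes from applying a functional equation of degree four and estimating the dual sum trivially.

Cancellation in related sums was found by Hough and Lee \cite{HL}. They removed the cusp of the fundamental domain, applied van der Corput's inequality to the remaining forms, and proved the subconvex bound $\xi(\frac12+i\tau)\ll|\tau|^{98/99+\epsilon}$ for Shintani's zeta function.

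The problem treated here is to lower the exponent $\frac35$ in \eqref{eq:rings}. Our main result is the following.

\begin{theorem}\label{thm:main}
The asymptotic formula \eqref{eq:rings} holds with $\theta=\frac{13}{23}=0.5652\ldots$
\end{theorem}

We prove this with an arbitrary fixed congruence condition, see Theorem \ref{thm:general}. There are two consequences.

\begin{corollary}\label{cor:irr}
The asymptotic formula \eqref{eq:irr} holds with $\theta=\frac{13}{23}$.
\end{corollary}

\begin{corollary}\label{cor:fields}
Fix $\delta>0$. As $X\to\infty$, uniformly for $X^{13/23+\delta}\le Y\le X$, the number of isomorphism classes of cubic fields $K$ with $X<\pm\operatorname{Disc}(K)\le X+Y$ is
\[\Big(\frac{C^\pm}{12\zeta(3)}+o(1)\Big)Y.\]
\end{corollary}

\begin{remark}
For $Y\ge X^{2/3+\delta}$, Corollary \ref{cor:fields} follows from the error term of Bhargava, Taniguchi and Thorne \cite{BTT} in the Davenport--Heilbronn theorem. See also \cite{Ahl} for recent work on that error term, which we do not improve.
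\end{remark}

\begin{remark}
Away from the cusp, \eqref{eq:rings} is a lattice point problem in $\R^4$ with dilation parameter $X^{1/4}$, and $\frac35$ corresponds to Hlawka's exponent for convex bodies. M\"uller \cite{Mu} and Guo \cite{Guo} improved Hlawka's exponent by Weyl differencing in several variables, and our first step is of the same kind. Our second step is a mean value estimate on the space of lattices.
\end{remark}

\subsection{Strategy of the proof and plan of the paper}
Let $a(n)$ denote the class numbers. The Voronoi summation formula leads to the sums
\[S=\sum_{n\asymp T^4}a(n)e(\lambda n^{1/4}),\qquad \lambda\asymp X^{1/4},\]
and Landau's exponent corresponds to the bound $S\ll T^4$. We show that
\begin{equation}\label{eq:intro}
S\ll\lambda^{2/7+\epsilon}T^{22/7}\qquad(\lambda\ge T^{5/4}).
\end{equation}
This is the fourth power of the bound that the exponent pair $(\frac1{14},\frac{11}{14})$ gives in one variable \cite{GK}.

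We write $S$ as an integral over $\SL_2(\R)/\SL_2(\Z)$ of sums of $e(\lambda\phi(x))$ over lattices in $\R^4$, where $\phi$ is the fourth root of the absolute discriminant. We average over all shifts $h$ of length at most $H=(T^3/\lambda)^{1/7}$ and apply the Cauchy--Schwarz inequality. On boxes of side $H^2$ the differenced phase is quadratic, and \eqref{eq:intro} requires square-root cancellation in these quadratic sums.

Square-root cancellation can fail on a given box. However, $\phi$ is homogeneous, so moving the box along a ray multiplies the quadratic form by a scalar $\rho$. A theorem of Buterus, G\"otze, Hille and Margulis \cite{BGHM} controls averages over $\rho$, and in four variables it gives square-root cancellation on average. In the critical range $\rho$ is small, and we first replace it by $-1/\rho$. The estimate degenerates with the determinant of the quadratic form and with the height of the lattice in the cusp. After integration each of these losses costs only a logarithm.

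The paper is organized as follows.
\begin{itemize}
\item Section \ref{sec:notation} contains the notation.
\item Section \ref{sec:quadratic} contains the mean value estimate for quadratic sums.
\item In Section \ref{sec:voronoi} we derive the Voronoi formula that we need.
\item In Section \ref{sec:unfolding} we state the bounds for the main body and for the cusp, and deduce Theorem \ref{thm:main}. They are proved in Sections \ref{sec:body} and \ref{sec:cusp}.
\item Section \ref{sec:cor} contains the proofs of the corollaries, and the appendix contains a computation with the third derivatives of $\phi$.
\end{itemize}

\section{Notation and set-up}\label{sec:notation}

\subsection{Asymptotic notation}
We put $e(z)=e^{2\pi iz}$. The number $\epsilon>0$ is arbitrarily small and need not be the same at each occurrence. A family of smooth functions on an open set is \emph{inert} if their supports lie in a fixed compact subset and their derivatives of each order are uniformly bounded. Implied constants may depend on $\epsilon$, on the inert families that occur, and on the weight $\Phi$ defined below.

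\subsection{Binary cubic forms}
We identify $x\in V=\R^4$ with the form $x_1u^3+x_2u^2v+x_3uv^2+x_4v^3$. Its discriminant is
\[D(x)=x_2^2x_3^2+18x_1x_2x_3x_4-4x_1x_3^3-4x_2^3x_4-27x_1^2x_4^2.\]
Put $V^\circ=\{D\ne0\}$ and $\phi=|D|^{1/4}$. The group $G=\SL_2(\R)$ acts by $(gx)(u,v)=x((u,v)g)$. It preserves $D$, and acts transitively with finite stabilizers on each of the sets $\{D=1\}$ and $\{D=-1\}$. Let $\Gamma=\SL_2(\Z)$.

A \emph{weight} is a $\Gamma$-invariant function $\Phi\colon\Z^4\to\CC$ that is periodic modulo some integer $m\ge1$. We set
\[a^\pm_\Phi(n)=\sum_{\substack{x\in\Gamma\backslash\Z^4\\ D(x)=\pm n}}\frac{\Phi(x)}{|\Gamma_x|},\qquad \xi^\pm(s,\Phi)=\sum_{n\ge1}\frac{a^\pm_\Phi(n)}{n^s}.\]
The series converges absolutely for $\operatorname{re}(s)>1$ \cite{Sh1}. Cubic rings correspond to $\GL_2(\Z)$-classes of integral forms, with matching discriminants and automorphism groups, and orders in cubic fields correspond to irreducible forms; see \cite[\S2]{BTT}. In particular $N^\pm(X)=\frac12\sum_{n\le X}a_1^\pm(n)$.

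For $W$ inert on $(0,\infty)$ we write
\[S^\pm_\Phi(W;T,\lambda)=\sum_{n\ge1}a^\pm_\Phi(n)W(n/T^4)e(\lambda n^{1/4}).\]

For $x\in V^\circ$ and $h\in V$ let $M(x,h)$ be the Hessian matrix at $x$ of the directional derivative $\partial_h\phi$. It is linear in $h$ and homogeneous of degree $-2$ in $x$.

\subsection{Choice of fundamental domain}
Let $g_t=\operatorname{diag}(t,t^{-1})\in G$, so that
\[g_tx=(t^3x_1,\,tx_2,\,t^{-1}x_3,\,t^{-3}x_4).\]
Covering $G/\Gamma$ by a Siegel set, we find a compact set $\mathcal C\subset G$ such that
\begin{equation}\label{eq:siegel}
\int_{G/\Gamma}|f(g)|\,\mathrm dg\ll\int_1^\infty\sup_{\kappa\in\mathcal C}|f(\kappa g_t)|\,\frac{\mathrm dt}{t^3}
\end{equation}
for every continuous function $f$ on $G/\Gamma$.

\subsection{Lattices}
For a lattice $\Delta$ in Euclidean space, let $\Delta^*$ be its dual and let $\alpha(\Delta)$ be the number of points of $\Delta$ in the closed unit ball. By taking differences, a set that is covered by $j$ unit balls contains $O(j\alpha(\Delta))$ points of $\Delta$.

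We shall use the lattices $\Lambda_t=mg_t\Z^4$ with $t\ge1$. The number $n_t(r)$ of points of $\Lambda_t$ of length at most $r$ satisfies $n_t(r)\asymp\prod_{j\in\{\pm1,\pm3\}}\max(1,rt^j)$, and the same holds for $\Lambda_t^*$. Hence, for $1\le r\le H$,
\begin{equation}\label{eq:lattice}
\alpha(\Lambda_t),\ \alpha(\Lambda_t^*)\ll t^4,\qquad n_t(H/2)\gg H^4,\qquad n_t(r)\ll(r/H)^2\,n_t(H/2).
\end{equation}
If $r\gg t^3$, then every ball of radius $r$ contains $O(r^4)$ points of $\Lambda_t$.

\section{Quadratic exponential sums}\label{sec:quadratic}

In this section $\Lambda\subset\R^4$ is a lattice of covolume $\asymp1$, and $B\ge1$. We put $\nu=\max(\alpha(\Lambda),\alpha(\Lambda^*))$. For a real symmetric matrix $A$ let
\[\cN(A)=\#\{(k,y)\in\Lambda\times\Lambda^*:\ |k|\le B,\ |Ak+y|\le B^{-1}\}.\]
Trivially $\cN(A)\ll\nu^2B^4$.

\subsection{Weyl's inequality}

\begin{lemma}\label{lem:weyl}
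Let $\omega$ be inert on $\R^4$. Uniformly in $A$ and in $z,\ell\in\R^4$,
\[\sum_{v\in z+\Lambda}\omega(v/B)\,e\big(\tfrac12\langle Av,v\rangle+\langle\ell,v\rangle\big)\ll B^2\cN(A)^{1/2}.\]
\end{lemma}

\begin{proof}
We square the absolute value, write the two variables as $v+k$ and $v$, and apply Poisson summation in $v$. The result is
\[\ll B^4\sum_{\substack{k\in\Lambda\\|k|\ll B}}\ \sum_{y\in\Lambda^*}(1+B|Ak+y|)^{-5}.\]
The points $(k/B,\,B(Ak+y))$ form a lattice in $\R^8$ that has $O(\cN(A))$ points in every unit ball. So the double sum is $O(\cN(A))$.
\end{proof}

\subsection{Averages over dilations}
Let $\SL_2(\R)$ act on $\R^8=\R^4\times\R^4$ as the sum of four copies of the standard representation. We use the case $d=4$ of the moment estimate in \cite[\S6]{BGHM}, which builds on work of Eskin, Margulis and Mozes \cite{EMM}.

\begin{theorem}[Buterus--G\"otze--Hille--Margulis]\label{thm:bghm}
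Let $\beta>\frac12$. For every lattice $\Delta\subset\R^8$ of covolume $1$ and every $g\in\SL_2(\R)$,
\[\int_{\operatorname{SO}(2)}\alpha(gk\Delta)^\beta\,\mathrm dk\ll_\beta\|g\|^{4\beta-2}\alpha(\Delta)^\beta.\]
\end{theorem}

In \cite{BGHM}, $\alpha(\Delta)$ denotes the largest reciprocal covolume of a sublattice of $\Delta$ of any rank. By Minkowski's second theorem this is comparable to our $\alpha(\Delta)$. We write
\[d_Z=\begin{pmatrix}Z^{-1}&0\\0&Z\end{pmatrix},\qquad u_s=\begin{pmatrix}1&0\\s&1\end{pmatrix},\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.\]

\begin{lemma}\label{lem:unit}
For every lattice $\Delta\subset\R^8$ of covolume $1$ and every $Z\ge1$,
\[\int_0^1\alpha(d_Zu_s\Delta)^{1/2}\,\mathrm ds\ll Z^\epsilon\alpha(\Delta)^{1/2}.\]
\end{lemma}

\begin{proof}
We have $u_s=b_sk_s$, where $k_s$ is the rotation by $\arctan s$ and
\[b_s=\frac1{\sqrt{1+s^2}}\begin{pmatrix}1&s\\0&1+s^2\end{pmatrix}.\]
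The matrices $d_Zb_sd_Z^{-1}$ are bounded, so $\alpha(d_Zu_s\Delta)\ll\alpha(d_Zk_s\Delta)$. By H\"older's inequality and Theorem \ref{thm:bghm}, the integral is $\ll Z^{2-1/\beta}\alpha(\Delta)^{1/2}$. We take $\beta$ close to $\frac12$.
\end{proof}

The lattice in the next proof is the one attached to a quadratic form in \cite{BGHM}. We keep track of the determinant of the form and of the shape of $\Lambda$.

\begin{proposition}\label{prop:dilation}
Let $M$ be an invertible real symmetric matrix with $\|M\|\ll1$. For every $R>0$,
\[\frac1R\int_R^{2R}\cN(\rho M)^{1/2}\,\mathrm d\rho\ll B^\epsilon\,\nu\,|\det M|^{-1/2}\big(1+(RB)^{-2}\big).\]
\end{proposition}

\begin{proof}
Suppose first that $RB<1$. A pair counted by $\cN(\rho M)$ then has $|y|\ll1$, which leaves $O(\nu)$ choices of $y$. Given $y$, the vector $k$ lies in the image of a unit ball under $(\rho BM)^{-1}$. Since $\|\rho BM\|\ll1$, this image is covered by $O((RB)^{-4}|\det M|^{-1})$ unit balls. Hence $\cN(\rho M)\ll\nu^2(RB)^{-4}|\det M|^{-1}$, which suffices.

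Now let $RB\ge1$. Write $M=EQ^2$, where $Q$ is positive definite and $E$ is an orthogonal involution commuting with $Q$. Put $\delta=\det Q=|\det M|^{1/2}$ and
\[\Delta=Q\Lambda\times EQ^{-1}\Lambda^*.\]
This lattice has covolume $1$. As $\|Q\|\ll1$, the image of a unit ball under $Q$ is covered by $O(1)$ unit balls, and its image under $Q^{-1}$ is covered by $O(\delta^{-1})$ unit balls. We have
\[d_Bu_\rho\big(Qk,\,EQ^{-1}y\big)=\big(B^{-1}Qk,\ BEQ^{-1}(\rho Mk+y)\big),\]
and therefore
\begin{equation}\label{eq:Nalpha}
\cN(\rho M)\ll\delta^{-1}\alpha(d_Bu_\rho\Delta).
\end{equation}
Every unit ball in $\R^4$ contains $O(\nu/\delta)$ points of $Q\Lambda$ and $O(\nu)$ points of $EQ^{-1}\Lambda^*$. Choosing the two components one after the other, we obtain
\begin{equation}\label{eq:start}
\alpha(u_s\Delta),\ \alpha(u_sJ\Delta)\ll\nu^2\delta^{-1}\qquad\text{for all }s\in\R.
\end{equation}
By \eqref{eq:Nalpha} it remains to show that
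\begin{equation}\label{eq:goal}
\frac1R\int_R^{2R}\alpha(d_Bu_\rho\Delta)^{1/2}\,\mathrm d\rho\ll B^\epsilon\nu\delta^{-1/2}.
\end{equation}

If $R\ge1$, we cover $[R,2R]$ by $O(R)$ intervals $[s_0,s_0+1]$. Lemma \ref{lem:unit}, applied to each lattice $u_{s_0}\Delta$, and \eqref{eq:start} give \eqref{eq:goal}.

If $B^{-1}\le R<1$, we put $Z=RB\in[1,B]$ and use the identity
\[d_Bu_\rho=\begin{pmatrix}R/\rho&(BZ)^{-1}\\0&\rho/R\end{pmatrix}d_Zu_{-1/\rho}J.\]
The first matrix on the right is bounded. Substituting $s=-1/\rho$, we see that the left side of \eqref{eq:goal} is
\[\ll R\int_{-1/R}^{-1/(2R)}\alpha(d_Zu_sJ\Delta)^{1/2}\,\mathrm ds.\]
We cover the range by $O(1/R)$ unit intervals and conclude as before.
\end{proof}

\section{Voronoi summation formula}\label{sec:voronoi}

In this section $\Phi$ is a $\GL_2(\Z/m\Z)$-invariant function on binary cubic forms modulo $m$, viewed as a weight. The following result is due to Shintani \cite{Sh1} for $\Phi=1$. The general case goes back to Datskovsky--Wright and F.~Sato; see \cite{TT} and \cite[\S2]{BTT}.

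\begin{theorem}\label{thm:shintani}
The functions $\xi^\pm(s,\Phi)$ extend to $\CC$, are holomorphic except for at most simple poles at $s=1$ and $s=\frac56$, and have polynomial growth in vertical strips. There is a weight $\widehat\Phi$ such that
\[\begin{pmatrix}\xi^+(1-s,\Phi)\\ \xi^-(1-s,\Phi)\end{pmatrix}
=\frac{3^{6s-2}m^{4s}}{2\pi^{4s}}\Gamma(s)^2\Gamma(s-\tfrac16)\Gamma(s+\tfrac16)
\begin{pmatrix}\sin2\pi s&\sin\pi s\\3\sin\pi s&\sin2\pi s\end{pmatrix}
\begin{pmatrix}\xi^+(s,\widehat\Phi)\\ \xi^-(s,\widehat\Phi)\end{pmatrix}.\]
\end{theorem}

The weight $\widehat\Phi$ is the finite Fourier transform of $\Phi$. It is supported on the forms whose middle coefficients are divisible by $3$, and it is periodic modulo $3m$. We put
\[\mathcal M^\pm_\Phi(X)=X\operatorname*{Res}_{s=1}\xi^\pm(s,\Phi)+\tfrac65X^{5/6}\operatorname*{Res}_{s=5/6}\xi^\pm(s,\Phi).\]
By Shintani's residue formulae, $\frac12\mathcal M_1^\pm(X)$ is the main term of \eqref{eq:rings}.

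Fix $\eta\in C_c^\infty(-1,1)$ with $\eta\ge0$ and $\int\eta=1$. For $F\ge2$ define
\[A(X)=\sum_{n\le X}a_\Phi^\pm(n),\qquad A_F(X)=\int A(Xe^{r/F})\eta(r)\,\mathrm dr.\]

\begin{proposition}\label{prop:voronoi}
Let $2\le F\le X$ and $\lambda=2\cdot3^{-3/2}m^{-1}X^{1/4}$. Then
\[A_F(X)-\mathcal M_\Phi^\pm(X)\ll\frac XF+X^{3/8+\epsilon}\Big(1+\sup T^{-5/2}\big|S^\pm_{\widehat\Phi}(W;T,\varsigma\lambda)\big|\Big).\]
The supremum is over $1\le T\le FX^{-1/4+\epsilon}$, over $\varsigma\in\{1,-1\}$, and over $W$ in an inert family.
\end{proposition}

\begin{proof}
Let $\widetilde\eta(z)=\int e^{zr}\eta(r)\,\mathrm dr$. This function decays rapidly in vertical strips, and
\[A_F(X)=\frac1{2\pi i}\int_{(2)}\xi^\pm(s,\Phi)X^s\,\widetilde\eta(s/F)\,\frac{\mathrm ds}s.\]
We move the contour to $s=-\epsilon+i\tau$. Since $\widetilde\eta(z)=1+O(|z|)$ near $0$, the poles contribute $\mathcal M^\pm_\Phi(X)+O(X/F)$. The ranges $|\tau|\ll1$ and $|\tau|\gg FX^\epsilon$ contribute $O(1)$.

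Let $c_0=3^{3/2}m/\pi$. For $|\tau|\ge1$, Theorem \ref{thm:shintani} and Stirling's formula give
\[\xi^\pm(s,\Phi)=|\tau|^{2+4\epsilon}f_0(\tau)\Big(\frac{c_0|\tau|}e\Big)^{-4i\tau}\xi^\pm(1-s,\widehat\Phi)+O(e^{-|\tau|}),\]
where $\tau^jf_0^{(j)}(\tau)\ll_j1$. We insert a smooth dyadic partition of unity. The part with $\varsigma\tau\asymp U$, where $1\le U\le FX^\epsilon$, equals
\[X^{-\epsilon}U^{1+4\epsilon}\sum_{n\ge1}\frac{a^\pm_{\widehat\Phi}(n)}{n^{1+\epsilon}}\int_0^\infty f\Big(\frac\tau U\Big)\exp\Big(i\varsigma\tau\log\frac{e^4nX}{(c_0\tau)^4}\Big)\,\mathrm d\tau\]
with $f$ inert on $(0,\infty)$. The phase is stationary only at $\tau_0=(nX)^{1/4}/c_0$, where it takes the value $4\varsigma\tau_0=2\pi\varsigma\lambda n^{1/4}$. Its second derivative is $-4\varsigma/\tau$. We apply stationary phase \cite[Lemma 3.1]{KPY} if $\tau_0\asymp U$, and we integrate by parts otherwise. Uniformly in $n$, the integral is
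\[U^{1/2}W_0(nX/U^4)\,e(\varsigma\lambda n^{1/4})+O(U^{-2})\]
with $W_0$ inert on $(0,\infty)$. The error terms contribute $O(1)$ in total.

Put $T=UX^{-1/4}$ and $W(y)=y^{-1-\epsilon}W_0(y)$. The main term of the dyadic piece is then
\[X^{3/8}T^{-5/2}S^\pm_{\widehat\Phi}(W;T,\varsigma\lambda).\]
For $T\le1$ this vanishes unless $T\gg1$, so it is $O(X^{3/8})$. Summing over the $O(\log X)$ values of $U$ completes the proof.
\end{proof}

\section{Unfolding}\label{sec:unfolding}

The precise form of \eqref{eq:intro} is the following.

\begin{theorem}\label{thm:twist}
Let $\Phi$ be a weight and let $W$ be inert on $(0,\infty)$. For $T\ge1$ and $|\lambda|\ge T^{5/4}$,
\[S^\pm_\Phi(W;T,\lambda)\ll|\lambda|^{2/7+\epsilon}T^{22/7}.\]
\end{theorem}

By conjugation we may take $\lambda>0$. If $\lambda>T^3$, or if $T$ is bounded, then the trivial bound $O(T^{4+\epsilon})$ suffices. In the proof of Theorem \ref{thm:twist} we therefore assume that $T$ is large and that
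\begin{equation}\label{eq:range}
T^{5/4}\le\lambda\le T^3,\qquad H=(T^3/\lambda)^{1/7}\in[1,T^{1/4}].
\end{equation}
The required bound is $T^{4+\epsilon}H^{-2}$.

We average over fundamental domains, as in \cite{Sh1} and \cite{BST}. Choose a smooth compactly supported function $w_0$ on $\{D=\pm1\}$ with $\int_Gw_0(gx)\,\mathrm dg=1$ for one, and hence every, $x$ in this set. Put $w_1(x)=w_0(x/\phi(x))W(|D(x)|)$ if $\pm D(x)>0$, and $w_1(x)=0$ otherwise. Unfolding gives
\[S^\pm_\Phi(W;T,\lambda)=\int_{G/\Gamma}\sum_{x\in\Z^4}\Phi(x)w_1(gx/T)e(\lambda\phi(x))\,\mathrm dg.\]
The functions $w=w_1\circ\kappa$ with $\kappa\in\mathcal C$ form an inert family on $V^\circ$. By \eqref{eq:siegel},
\begin{equation}\label{eq:unfold}
S^\pm_\Phi(W;T,\lambda)\ll\int_1^\infty\sup_w|\cS_t(w)|\,\frac{\mathrm dt}{t^3},\qquad
\cS_t(w)=\sum_{x\in\Z^4}\Phi(x)w(g_tx/T)e(\lambda\phi(x)).
\end{equation}
We prove the following two bounds, for $w$ inert on $V^\circ$ and under the assumption \eqref{eq:range}.

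\begin{proposition}\label{prop:body}
For $1\le t\le H$ we have $\cS_t(w)\ll T^{4+\epsilon}t^2H^{-2}$.
\end{proposition}

\begin{proposition}\label{prop:cusp}
There is a constant $C$ such that, for all $t\ge1$,
\[\cS_t(w)\ll T^4+T^3t^3\,\mathbf 1_{t^3\le C\lambda}.\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:twist}]
In \eqref{eq:unfold} we use Proposition \ref{prop:body} for $t\le H$ and Proposition \ref{prop:cusp} for $t>H$. This gives
\[S^\pm_\Phi(W;T,\lambda)\ll T^{4+\epsilon}H^{-2}+\lambda^{1/3}T^3.\]
The last term equals $T^4H^{-7/3}$, so it is smaller than the first.
\end{proof}

Theorem \ref{thm:main} is the case $\Phi=1$ of the next statement.

\begin{theorem}\label{thm:general}
Let $\Phi\ge0$ be a $\GL_2(\Z/m\Z)$-invariant function on binary cubic forms modulo $m$. Then
\[\sum_{n\le X}a^\pm_\Phi(n)=\mathcal M^\pm_\Phi(X)+O(X^{13/23+\epsilon}).\]
\end{theorem}

\begin{proof}
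Let $X$ be large and $F\asymp X^{10/23}$. In Proposition \ref{prop:voronoi} we have $T\ll X^{17/92+\epsilon}$. As $\frac54\cdot\frac{17}{92}<\frac14$, Theorem \ref{thm:twist} applies, and
\[X^{3/8}T^{-5/2}\big|S^\pm_{\widehat\Phi}(W;T,\varsigma\lambda)\big|\ll X^{\frac38+\frac1{14}+\epsilon}\,T^{\frac9{14}}\ll X^{\frac38+\frac1{14}+\frac9{14}\cdot\frac{17}{92}+\epsilon}=X^{\frac{13}{23}+\epsilon}.\]
Hence $A_F(X)=\mathcal M^\pm_\Phi(X)+O(X^{13/23+\epsilon})$. Since $\Phi\ge0$, we have
\[A_F(Xe^{-1/F})\le A(X)\le A_F(Xe^{1/F}),\]
and the main terms at the two ends differ by $O(X/F)$.
\end{proof}

\section{Bounds in the main body}\label{sec:body}

In this section we prove Proposition \ref{prop:body}. Let $1\le t\le H$ and $\Lambda=\Lambda_t$. We split $\cS_t(w)$ into residue classes modulo $m$ and use the invariance of $\phi$. It is then enough to bound
\[\Sigma=\sum_{x\in z+\Lambda}w(x/T)e(\lambda\phi(x))\]
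uniformly in $z\in V$. Since $t^3\le T$, a ball of radius $O(T)$ contains $O(T^4)$ points of $z+\Lambda$.

\subsection{Cauchy--Schwarz}
We average over the shifts $x\mapsto x+h$ with $h\in\Lambda$ and $|h|\le H/2$, and apply the Cauchy--Schwarz inequality in $x$. This gives
\begin{equation}\label{eq:vdc}
|\Sigma|^2\ll\frac{T^4}{n_t(H/2)}\sum_{\substack{h\in\Lambda\\|h|\le H}}|\Sigma_h|,
\end{equation}
where
\[\Sigma_h=\sum_{x\in z+\Lambda}w\Big(\frac{x+h}T\Big)\overline{w\Big(\frac xT\Big)}e(\psi(x)),\qquad\psi(x)=\lambda\big(\phi(x+h)-\phi(x)\big).\]
For $|h|\le1$ we use the trivial bound $\Sigma_h\ll T^4$. We claim that
\begin{equation}\label{eq:claim}
\Sigma_h\ll T^{4+\epsilon}\,\frac{t^4}{H^4}\Big(\frac H{|h|}\Big)^2\qquad(1<|h|\le H).
\end{equation}

\subsection{Reduction to quadratic sums}
Put $B=H^2\le T^{1/2}$. Fix a smooth function $\omega_0$ supported in the unit ball, with $\int\omega_0=1$. Let $\Theta(x_0)$ be the sum $\Sigma_h$ with the extra factor $\omega_0((x-x_0)/B)$ inserted. Then
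\[\Sigma_h=B^{-4}\int_V\Theta(x_0)\,\mathrm dx_0.\]
Because $T$ is large, $\Theta(x_0)$ vanishes unless $x_0=rT\zeta$, where $r\asymp1$ and $\zeta$ lies in a fixed compact set $\Omega$ of unit vectors in $V^\circ$.

Consider such a point $x_0$. Within distance $B$ of it, the derivatives of $\psi$ of order $j$ are $O_j(\lambda HT^{-j})$. For $j\ge3$ this is $O_j(B^{-j})$, since $\lambda HB^3=T^3$. Moreover the Hessian of $\psi$ at $x_0$ equals
\[\lambda M(x_0,h)+O(\lambda H^2T^{-3})=\lambda M(x_0,h)+O(B^{-2}).\]
It follows that the function
\[v\longmapsto\psi(x_0+Bv)-\psi(x_0)-B\langle\nabla\psi(x_0),v\rangle-\tfrac12\lambda B^2\langle M(x_0,h)v,v\rangle\]
has bounded derivatives of every order on the unit ball. We absorb its exponential into the smooth weight, and Lemma \ref{lem:weyl} yields
\[\Theta(x_0)\ll B^2\,\cN\big(\lambda M(x_0,h)\big)^{1/2}.\]

\subsection{Averaging along rays}
Put $h_0=h/|h|$ and $R=\lambda|h|T^{-2}$. By homogeneity,
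\[\lambda M(rT\zeta,h)=Rr^{-2}M(\zeta,h_0).\]
Passing to polar coordinates, we obtain
\[\Sigma_h\ll\frac{T^4}{B^2}\int_\Omega\int_{r\asymp1}\cN\big(Rr^{-2}M(\zeta,h_0)\big)^{1/2}\,\mathrm dr\,\mathrm d\zeta.\]
By \eqref{eq:range} we have $RB=|h|TH^{-5}\ge|h|/H$, and by \eqref{eq:lattice} we have $\nu\ll t^4$. To the inner integral we apply either Proposition \ref{prop:dilation}, on $O(1)$ dyadic intervals, or the trivial bound $\cN\ll\nu^2B^4$. We get
\[\Sigma_h\ll T^{4+\epsilon}\,\frac{t^4}{H^4}\Big(\frac H{|h|}\Big)^2\int_\Omega\min\big(B^2,\,|\det M(\zeta,h_0)|^{-1/2}\big)\,\mathrm d\zeta.\]
By Corollary \ref{cor:sublevel} of the appendix, the last integral is $O(\log2B)$ uniformly in $h_0$. This proves \eqref{eq:claim}.

\subsection{Conclusion}
By \eqref{eq:lattice} there are $O(t^4)$ vectors $h\in\Lambda$ with $|h|\le1$. A dyadic decomposition and \eqref{eq:lattice} also give
\[\sum_{\substack{h\in\Lambda\\1<|h|\le H}}(H/|h|)^2\ll n_t(H/2)\log2H.\]
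We insert these estimates and \eqref{eq:claim} into \eqref{eq:vdc}, and use $n_t(H/2)\gg H^4$. The result is $|\Sigma|^2\ll T^{8+\epsilon}t^4H^{-4}$, which proves Proposition \ref{prop:body}.

\section{Bounds in the cusp}\label{sec:cusp}

In this section we prove Proposition \ref{prop:cusp}. If a form with $x_1\ne0$ contributes to $\cS_t(w)$, then $t^3\ll T$. In that case the whole sum has $O(T^4)$ terms, and we are done.

Otherwise every contributing form has $x_1=0$. Write $y=g_tx/T$. Then
\[D(y)=y_2^2(y_3^2-4y_2y_4),\]
and $y$ lies in a fixed compact subset of $V^\circ$. Hence $|y_2|\asymp1$. So $x_2$ is a non-zero integer of size $T/t$, and in particular $t\ll T$. There are $O(T^2)$ choices of $(x_2,x_3)$ and $O(Tt^3)$ choices of $x_4$. This gives $\cS_t(w)\ll T^3t^3$.

Suppose finally that $t^3>C\lambda$. We fix $x_2$, $x_3$ and the class of $x_4$ modulo $m$, and apply Poisson summation in $x_4$. The sum over $x_4$ is
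\[\ll Tt^3\sum_{j\in\Z}\Big|\int_\R w(y)\,e\Big(T\lambda\phi(y)-\frac{jTt^3y_4}m\Big)\,\mathrm dy_4\Big|.\]
On the support of the integrand, $|\partial\phi/\partial y_4|=|y_2|^3|D(y)|^{-3/4}\asymp1$. If $C$ is large, the derivative of the phase is therefore $\gg T\lambda(1+|j|)$ for every $j$, including $j=0$. Its higher derivatives are $O(T\lambda)$. By repeated integration by parts each integral is $O((T\lambda(1+|j|))^{-10})$. As $t\ll T$, we obtain $\cS_t(w)\ll1$. This proves Proposition \ref{prop:cusp}, and completes the proofs of Theorems \ref{thm:twist}, \ref{thm:general} and \ref{thm:main}.

\section{Irreducible forms and cubic fields}\label{sec:cor}

\subsection{Reducible rings}
Below $d$ runs over fundamental discriminants, and $\chi_d$ is the Kronecker symbol.

\begin{lemma}\label{lem:char}
For every sequence $(c_k)$ with $|c_k|\le1$ there is $\kappa=O(1)$ such that, for all $Z\ge1$,
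\[\sum_{k\ge1}\ \sum_{0<\pm d\le Z/k^2}c_k\chi_d(k)=\kappa Z+O(Z^{1/2+\epsilon}).\]
The implied constants do not depend on the sequence.
\end{lemma}

\begin{proof}
We may include $d=1$, at a cost of $O(Z^{1/2})$. Write $d=d_0(-1)^{(n-1)/2}n$, with $d_0\in\{1,-4,8,-8\}$ and $n$ positive, odd and squarefree. Then $\chi_d(k)=\chi_{d_0}(k)(\frac kn)$, and the sign of $d$ determines $n$ modulo $4$. We detect squarefreeness by $\sum_{q^2\mid n}\mu(q)$. It then suffices to prove the same kind of formula for
\[\sum_{k\ge1}c_k\sum_{\substack{n\le Z/k^2\\ n\equiv n_0\ (\mathrm{mod}\ 4)}}\Big(\frac kn\Big),\qquad n_0=\pm1.\]
Indeed, we apply that formula with $Z/(|d_0|q^2)$ in place of $Z$ and sum over odd $q$. Completing the sum of the main terms costs $O(Z^{1/2})$.

If $k$ is a square, the inner sum is $\kappa_kZ/k^2+O(k^\epsilon)$ with $0\le\kappa_k\le1$. These terms give $\kappa Z+O(Z^{1/2})$. If $k$ is not a square, the inner sum is $O(k^{1/2}\log2k)$ by the P\'olya--Vinogradov inequality. So the non-squares $k\le Z^{1/3}$ contribute $O(Z^{1/2+\epsilon})$.

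For non-squares $k\asymp K\ge Z^{1/3}$ we have $n\ll N=Z/K^2\le K$. We separate the variables by Perron's formula. Heath-Brown's large sieve \cite[Corollary 4]{HB} bounds a bilinear form in $(\frac kn)$ with bounded coefficients by $(KN)^\epsilon(KN^{1/2}+K^{1/2}N)$. This is $O(Z^{1/2+\epsilon})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:irr}]
By Datskovsky and Wright \cite[Theorem 6.1]{DW}, the orders $R$ in an \'etale cubic $\Q$-algebra $L$ satisfy
\begin{equation}\label{eq:DW}
\sum_{R\subset O_L}[O_L:R]^{-s}=\zeta(2s)\zeta(3s-1)\frac{\zeta_L(s)}{\zeta_L(2s)}.
\end{equation}
So there are $O(Z^{1+\epsilon})$ orders of index at most $Z$, uniformly in $L$. A cyclic cubic field has discriminant $f^2$, and there are $O(f^\epsilon)$ such fields for each $f$. Thus the orders in cyclic cubic fields and in $\Q^3$ contribute $O(X^{1/2+\epsilon})$ to our counts. Orders in the other cubic fields have no non-trivial automorphisms.

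For $L=\Q\times\Q(\sqrt d)$ the series \eqref{eq:DW} equals
\[\zeta(s)\zeta(3s-1)\prod_p\big(1+p^{-s}+\chi_d(p)p^{-s}+\chi_d(p^2)p^{-2s}\big).\]
Its $f$-th coefficient is $\sum_{kl=f}c(k,l)\chi_d(k)$, where $c(k,l)$ does not depend on $d$. Moreover $0\le c(k,l)\le c(l)$, where $c(l)$ is the $l$-th coefficient of $\zeta(s)^2\zeta(3s-1)$. Since $|\operatorname{Aut}(L)|=2$, we obtain
\[N^\pm(X)-N^\pm_{\mathrm{irr}}(X)=\frac12\sum_{l\le\sqrt X}\ \sum_{k\ge1}\ \sum_{0<\pm d\le X/(kl)^2}c(k,l)\chi_d(k)+O(X^{1/2+\epsilon}).\]
We apply Lemma \ref{lem:char} for each $l$, and use $\sum_{l\le Z}c(l)\ll Z^{1+\epsilon}$. The right side becomes $\kappa X+O(X^{1/2+\epsilon})$ for some constant $\kappa$. The corollary now follows from Theorem \ref{thm:main}, the coefficient of $X$ being determined by Davenport's theorem.
\end{proof}

\subsection{Short intervals}

\begin{proof}[Proof of Corollary \ref{cor:fields}]
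Put $\theta=\frac{13}{23}$ and take $\epsilon<\delta$. Let $I(k)$ be the number of cubic rings $R$ with $X<\pm k\operatorname{Disc}(R)\le X+Y$. Theorem \ref{thm:main} gives
\[I(k)\ll Y/k+(X/k)^{\theta+\epsilon}.\]
We use the standard facts on overrings recalled in \cite[\S2]{BTT}. A cubic ring that is not maximal at $p$ either has the form $\Z+pR'$, or has index $p$ in another cubic ring. A cubic ring has at most $3$ subrings of index $p$, unless it has the form $\Z+pR'$, in which case it has at most $p+1$. Also $\operatorname{Disc}(\Z+pR')=p^4\operatorname{Disc}(R')$. Hence the number of rings in our interval that fail to be maximal at some prime $p>P$ is at most
\begin{equation}\label{eq:tail}
\sum_{p>P}\big(3I(p^2)+I(p^4)+(p+1)I(p^6)\big)\ll\frac YP+X^{\theta+\epsilon}.
\end{equation}
Here we used $2\theta>1$.

Maximality at $p$ is an invariant condition modulo $p^2$ \cite{DH}. For fixed $P$, Theorem \ref{thm:general} therefore shows that the weighted number of rings in the interval that are maximal at all $p\le P$ is $(r_P+o(1))Y$. The constants $r_P$ decrease to a limit $r$. By \eqref{eq:tail}, the weighted number of maximal rings in the interval is $(r+o(1))Y$.

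The maximal orders of the algebras $\Q\times\Q(\sqrt d)$ contribute $\frac3{2\pi^2}Y+O(X^{1/2})$, and the cyclic cubic fields contribute $O(X^{1/2+\epsilon})$. So the number of cubic fields in the interval is $(r-\frac3{2\pi^2}+o(1))Y$. Taking $Y=X$, the Davenport--Heilbronn theorem \cite{DH} identifies this constant as $C^\pm/(12\zeta(3))$.
\end{proof}

\section{Appendix: the third derivatives of $\phi$}

\begin{proposition}\label{prop:order}
Let $h\ne0$. The function $x\mapsto\det M(x,h)$ vanishes to order at most $2$ at every point of $V^\circ$.
\end{proposition}

\begin{corollary}\label{cor:sublevel}
Let $\Omega\subset V^\circ$ be a compact set of unit vectors. Uniformly for $|h|=1$ and $\delta>0$, the set of $\zeta\in\Omega$ with $|\det M(\zeta,h)|\le\delta$ has spherical measure $O(\delta^{1/2})$.
\end{corollary}

\begin{proof}
By homogeneity it suffices to bound the Lebesgue measure of the corresponding set of $x\in[1,2]\Omega$, and we may assume $\delta\le1$. By Proposition \ref{prop:order}, each pair $(x,h)$ has a convex neighbourhood on which $|\partial_v^j\det M|\gg1$, for some $j\le2$ and some fixed direction $v$ in the variable $x$. There the sublevel set meets each line in the direction $v$ in a set of measure $O(\delta^{1/2})$. We conclude by Fubini's theorem and compactness.
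\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:order}]
The entries of $\phi(x)^{-1}M(x,h)$ are rational functions of $x$, regular where $D\ne0$. So $\det M=\pm\cH$, where $\cH=D\det(\phi^{-1}M)$ is rational, and we may work over $\CC$. The substitution $g\in\GL_2(\CC)$ multiplies $D$ by $(\det g)^6$. Hence $\cH(gx,gh)$ equals $\cH(x,h)$ times a power of $\det g$.

The group $\GL_2(\CC)$ is transitive on $\{D\ne0\}$, so it suffices to consider $x_0=u^3+v^3$. Suppose that $\cH(\cdot,h)$ vanishes to order at least $3$ at $x_0$. Then
\begin{equation}\label{eq:triple}
g\longmapsto\cH(x_0,gh)\quad\text{vanishes to order at least $3$ at }g=1.
\end{equation}

We write forms as $au^3+3bu^2v+3cuv^2+dv^3$, so that
\[-D/27=a^2d^2-6abcd+4(ac^3+db^3)-3b^2c^2.\]
With $a=1+s+q$ and $d=1+s-q$, the expansion at $x_0$ up to order three is
\[(-D/27)^{1/4}=1+s-\tfrac12q^2-\tfrac32bc+\big(\tfrac12sq^2+\tfrac32sbc+b^3+c^3\big)+\cdots.\]
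From now on $(a,b,c,d)$ are the coordinates of $h$, and $s=(a+d)/2$, $q=(a-d)/2$. Up to a non-zero constant, $\cH(x_0,h)$ is the Hessian determinant of the cubic term:
\[\det\begin{pmatrix}0&q&\frac32c&\frac32b\\ q&s&0&0\\ \frac32c&0&6b&\frac32s\\ \frac32b&0&\frac32s&6c\end{pmatrix}=\frac94P,\qquad P=q^2s^2-16q^2bc+3s^2bc-6s(b^3+c^3).\]

\emph{Case 1: $D(h)\ne0$.} The map $g\mapsto gh$ is a local isomorphism. By \eqref{eq:triple}, all second derivatives of $P$ vanish at $h$. From
\[P_{bb}=-36sb,\quad P_{cc}=-36sc,\quad P_{sb}=6sc-18b^2,\quad P_{sc}=6sb-18c^2\]
we get $b=c=0$. Then $P_{qq}=2s^2$ and $P_{ss}=2q^2$ give $h=0$, a contradiction.

\emph{Case 2: $D(h)=0$.} The substitution $v\mapsto zv$ turns $16P$ into $\sum_{j=0}^4P_jz^{3j}$, where
\begin{gather*}
P_0=a^4,\qquad P_1=-52a^2bc-48ab^3,\qquad P_3=-52d^2bc-48dc^3,\qquad P_4=d^4,\\
P_2=-2a^2d^2+152abcd-48(ac^3+db^3).
\end{gather*}
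By \eqref{eq:triple} we have $\sum_jP_jy^j=(1-y)^3(P_0-P_4y)$, that is,
\begin{equation}\label{eq:system}
P_1=-3a^4-d^4,\qquad P_2=3a^4+3d^4,\qquad P_3=-a^4-3d^4.
\end{equation}

Suppose that $ad=0$. Then \eqref{eq:system} gives $a=d=0$, and $D(h)=0$ gives $bc=0$. By symmetry we may take $h=3bu^2v$ with $b\ne0$. The substitution $v\mapsto v+zu$ now turns $16P$ into $b^4(81z^4-144z)$. This has a simple zero at $z=0$, which contradicts \eqref{eq:triple}.

So $ad\ne0$, and we scale $h$ to have $ad=1$. Put $\mu=bc$ and $\sigma=a^2+d^2$. The first and third equations of \eqref{eq:system} become
\begin{equation}\label{eq:bc}
48db^3=3a^2+d^6-52\mu,\qquad48ac^3=a^6+3d^2-52\mu.
\end{equation}
Adding them gives $48(db^3+ac^3)=\sigma^3-104\mu$. We insert this into $D(h)=0$ and into the second equation of \eqref{eq:system}, and find
\begin{equation}\label{eq:sigma}
\sigma^3=36\mu^2+176\mu-12,\qquad3\sigma^2=16+80\mu-36\mu^2.
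\end{equation}
Multiplying the two equations \eqref{eq:bc} gives
\[2304\mu^3=3(\sigma^2-2)^2+4-52\mu\sigma^3+2704\mu^2.\]
In view of \eqref{eq:sigma}, this says that $\mu$ is a root of
\[f_1=81\mu^4-1143\mu^3-854\mu^2+217\mu+7.\]
Computing $\sigma^6$ from \eqref{eq:sigma} in two ways shows that $\mu$ is also a root of
\[f_2=4(4+20\mu-9\mu^2)^3-27(9\mu^2+44\mu-3)^2.\]
Modulo $5$ we have
\[f_2\equiv-(\mu-1)^2\big(f_1+\mu(\mu-1)\big),\qquad f_1(0)\equiv2,\qquad f_1(1)\equiv3.\]
So $f_1$ and $f_2$ are coprime modulo $5$. The leading coefficient of $f_1$ is prime to $5$, so by Gauss's lemma they are coprime over $\Q$. They have no common root, and this contradiction completes the proof.
\end{proof}

\end{document}
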